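\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Bb}{\overline{B}}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\cX}{\mathcal X}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\fS}{\mathfrak S}
\newcommand{\bE}{\mathbb E}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bC}{\mathbb C}
\newcommand{\sA}{\mathsf A}
\newcommand{\hgt}{\mathsf h}
\newcommand{\ep}{\epsilon}
\newcommand{\BN}{\mathrm{BN}}
\newcommand{\sep}{\mathrm{sep}}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\Aut}{Aut}

\title[Kodaira dimension of labeled and unlabeled strata]
{On the Kodaira dimension of labeled and unlabeled strata of holomorphic differentials}
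\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every non-hyperelliptic component of every projectivized stratum of holomorphic differentials with labeled zeros is of general type for $g\geq 15$. For $g\geq 103$ we also determine the Kodaira dimension of all strata with unlabeled zeros: apart from three explicit uniruled series, all their components are of general type. The proofs use weighted averages of generalized Weierstrass divisors and new criteria for extending pluricanonical forms.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a partition $\mu=(m_1,\dots,m_n)$ of $2g-2$ into positive integers. The projectivized stratum $\mathbb P\Omega\mathcal M_{g,n}(\mu)$ parameterizes smooth complex curves with labeled points $z_1,\dots,z_n$ such that $\sum m_iz_i$ is canonical. Its quotient by the group $\Aut(\mu)$ permuting zeros of equal order is the \emph{unlabeled} stratum, which lies in the projectivized Hodge bundle. Connected components are distinguished by hyperellipticity and spin parity (\cite{KZ}), and the hyperelliptic ones are unirational. Birational statements below refer to coarse moduli spaces.

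The strata are uniruled for $g\le 9$, and so are many of them for $g=10,11$ (\cite{Bar}, \cite{Bud}). Chen, Costantini and M\"oller \cite[Theorems~1.4--1.6]{CCM} proved general type for the odd spin minimal strata with $g\geq13$ and, in unspecified large genus, for certain labeled strata with few zeros or with zeros of equal order. Their results leave out unbalanced signatures, even spin components and unlabeled zeros. The even spin minimal strata were treated by Bud, Chen and M\"oller \cite{BCM} for $g=31$ and $g\geq33$. Our first result has no restriction on the signature or the parity.

\begin{theorem}\label{thm:lab}
For $g\geq15$ every non-hyperelliptic component of every stratum of holomorphic differentials with labeled zeros is of general type.
\end{theorem}

By the uniruled examples in genus $11$, this bound is within three of the best possible one.

Without labels the answer depends on $\mu$ in every genus. Gendron \cite{Gen} observed that the series (ii) and (iii) below have negative Kodaira dimension. He obtained general type in large genus for $(g-1,1^{g-1})$ and for the connected strata with $n=g-1$, all of which dominate $\mathcal M_g$. The odd component of $(2^{g-1})$ is birational to the odd spin moduli space, treated in \cite{FV}. We show that in large genus there are no further exceptions.

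\begin{theorem}\label{thm:unlab}
For $g\geq103$ a component of a stratum of holomorphic differentials with unlabeled zeros is of general type, unless
\begin{itemize}
\item[(i)] it is hyperelliptic, or
\item[(ii)] $\mu$ has at least $g$ entries equal to one, or
\item[(iii)] it is the even spin component for $\mu=(2^{g-1})$.
\end{itemize}
In these three cases it is uniruled.
\end{theorem}

Like \cite{CCM}, we combine a divisor pulled back from $\Mb_g$ with twisted generalized Weierstrass divisors. Averaging over many Weierstrass divisors was proposed in the introduction of that paper. Three ingredients make this work.

First, we improve the divisors. In even genus we show that the Petri divisor of \cite{EH} contains no non-hyperelliptic component (Section~\ref{sec:classes}). For Weierstrass divisors we double the vanishing order of \cite[Corollary~7.6]{CCM} at the middle twist, and we give a determinantal version for even spin (Section~\ref{sec:W}). A related even spin divisor was obtained by clutching in \cite{BCM}.

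Second, we replace the compensation divisor of \cite[Proposition~1.3]{CCM} by conditions that are much weaker on the critical level graphs. We obtain them from a logarithmic form of the Reid--Tai argument (\cite{Tai}, \cite{HM}), applied to one-parameter degenerations (Section~\ref{sec:ext}).

Third, we choose the averages. For labeled zeros the coefficients of the Weierstrass divisors are random, with prescribed small covariances (Section~\ref{sec:lab}). For unlabeled zeros their mean is shifted, and the Hodge index theorem absorbs the ramification along colliding zeros (Section~\ref{sec:unlab}).

We quote the case of the odd spin minimal strata from \cite{CCM}. No other part of the proofs depends on a computer. We do not settle the labeled strata with $g\le14$, see Remark~\ref{rem:limit}, and we do not expect the bound $103$ to be optimal.

\section{The canonical class and pullback divisors}\label{sec:classes}

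This section fixes notation and collects the classes that do not come from Weierstrass conditions. Throughout, $g\geq15$, $M=2g-2$ and $a_i=m_i+1$. Let $B$ be a non-hyperelliptic component of the labeled stratum and $\Bb$ its compactification by multi-scale differentials (\cite{BCGGM2}). This is a smooth Deligne--Mumford stack with projective coarse space (\cite[Theorem~1.1]{CCM}). We write $K$ for its canonical class and $X\succeq Y$ if $X-Y$ is pseudo-effective.

\subsection{Level graphs and tautological classes}

The boundary $D=D_h+\sum_\Gamma D_\Gamma$ has normal crossings. Here $\Gamma$ runs over two-level graphs without horizontal edges. Such a graph has $v^\top$ top vertices, and its prongs $p_e$ have least common multiple $\ell_\Gamma$. For a function $R$ on these graphs we put
\[ [R]=\sum_\Gamma \ell_\Gamma R(\Gamma)D_\Gamma. \]

An edge of a stable graph is a \emph{tail edge} if it separates off a part of genus zero, and \emph{essential} otherwise. The lower end of a tail edge of $\Gamma$ is a \emph{tail}. Unless stated otherwise, $v$ denotes a bottom vertex that is not a tail. It has genus $g_v$ and $E_v$ edges, with largest prong $p_v$. We call $v$ \emph{odd} if all its prongs are odd, and put
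\[ \chi_v=2g_v-2+E_v\geq0,\qquad P_v=\sum_{e\ni v}p_e,\qquad P_v^-=\sum_{e\ni v}1/p_e. \]
For a vector $(c_1,\dots,c_n)$ and a set $S$ of markings let $c_S=\sum_{i\in S}c_i$, and let $c_v$ be this sum over the markings on $v$. Thus $m_v=\chi_v+P_v$. Summing over $v$ defines functions $\chi$, $P$, $P^-$ of $\Gamma$. Let $P^\sep$ be the sum of $1/p_e$ over the essential separating edges.

Let $\pi\colon\cX\to\Bb$ be the universal curve with rational tails contracted (\cite{Has}). Its sections $S_i$ avoid the nodes but may meet each other. Put
\[ \xi=c_1(\cO(-1)),\quad \kappa=\pi_*(\omega_\pi^2),\quad \psi_i=S_i^*\omega_\pi,\quad \Delta_{ij}=\pi_*(S_iS_j),\quad \delta=D_h+[P^-]. \]
Then $\delta$ is the pullback of the boundary of $\Mb_g$, and $\kappa=12\lambda_1-\delta$. The classes $\kappa$ and $\psi_i$ are nef. Moreover $\kappa+\sum_{i\in I}\psi_i$ is big whenever $B\to\mathcal M_{g,I}$ is generically finite onto its image, since it is the pullback of an ample class on a fiber power of the universal stable curve.

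A tail with prong $p$ and $k$ markings contributes $1/p$ to the function defining $\Delta_{ij}$ if it carries $i$ and $j$. Let $T$ be the divisor $[R]$ for which each such tail contributes $(k-1)/p$ to $R$.

The universal differential gives $\omega_\pi=\pi^*\xi+\sum m_iS_i+V$, where $V$ is the sum of the bottom components over the $D_\Gamma$ with multiplicities $\ell_\Gamma$. Intersecting with $S_i$, $\omega_\pi$ and $V$ yields
\begin{equation}\label{eq:rel}
a_i\psi_i=\xi+\sum_{j\ne i}m_j\Delta_{ij}+[\mathbf 1_i],\qquad
\kappa=M\xi+\sum_im_i\psi_i+[\chi]
\end{equation}
and $\pi_*(V^2)=-[P]$. Here $\mathbf 1_i$ indicates that $i$ lies on a bottom vertex that is not a tail.

Let $x_1,\dots,x_N$ be period coordinates, where $N=M+n+1$. The form
\[ \Omega=\sum_j(-1)^jx_j\,dx_1\wedge\dots\wedge\widehat{dx_j}\wedge\dots\wedge dx_N \]
is, up to sign, a section of $K+D-N\xi$. By the local computation that proves \cite[Theorem~1.1]{CMZ}, its divisor is $[N^\perp]$, where $N^\perp$ is the dimension of the unprojectivized bottom level. If $n^\perp$ markings lie on the bottom level, then
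\[ N^\perp=\chi+n^\perp-\#\{\text{tails}\}-(v^\top-1). \]
Together with \eqref{eq:rel} this gives
\begin{equation}\label{eq:K}
K+D=\kappa+\sum_i\psi_i+\xi+T-[v^\top-1].
\end{equation}

\subsection{Sections on the general curve}

Call $\ep\in\bZ^n$ \emph{admissible} if $\ep_i=2\alpha_i-m_i$ for integers $0\le\alpha_i\le m_i$ with sum $g-1$.

\begin{lemma}\label{le:h0}
Let $(X,z_1,\dots,z_n)\in B$ be general and let $Z$ be an effective divisor supported on the $z_i$.
\begin{itemize}
\item[(a)] We have $h^0(Z)=1$ if $\deg Z\le g-2$, or if $\deg Z=g-1$ and $B$ is not of even spin.
\item[(b)] If $B$ is of even spin, then $\vartheta=\sum\frac{m_i}2z_i$ has $h^0(\vartheta)=2$. Moreover $h^0(\sum\alpha_iz_i)=1$ for every admissible $\ep$ with some $\ep_i=2$.
\end{itemize}
\end{lemma}

\begin{proof}
By \cite{KZ} we can merge zeros while staying in non-hyperelliptic components and preserving the parity. If $\mu$ has an odd entry, we can reach the odd minimal component. By \cite{Bul} the gaps at the zero of a general odd minimal differential are $1,\dots,g-1,2g-1$. In the even case they are $1,\dots,g-2,g,2g-1$. Semicontinuity gives (a) and $h^0(\vartheta)=2$.

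For the last claim merge all zeros except $z_i$ to a point $z'$. The divisor becomes $\vartheta+z_i-z'$. By (a) and Riemann--Roch, $H^0(\vartheta+z_i)=H^0(\vartheta)$, and $z'$ is not a base point.
\end{proof}

\subsection{The Brill--Noether and Petri divisors}

Put
\[ \beta=\frac{g-1}{g+3}\quad(g\text{ odd}),\qquad \beta=\frac{6k^2-13k+6}{6k^2+k-6}\quad(g=2k-2). \]
Then $\beta>3/4$ and $1-\beta<28/(3M)$. We have $\beta=7/9$ for $g=15$, $\beta=125/163$ for $g=16$, and $\beta>22/23$ for $g\geq103$.

\begin{prop}\label{prop:BN}
The class $\BN=\kappa-\beta\delta-7.4\,[P^\sep]$ is effective.
\end{prop}

\begin{proof}
For odd $g$ the Brill--Noether divisor has class proportional to
\[ (g+3)\lambda_1-\tfrac{g+1}6\delta_0-\sum_{i\geq1} i(g-i)\delta_i \]
by \cite{HM}. It does not contain the image of $B$ (\cite{Bud}, \cite[Lemma~6.7]{CCM}), and the claim follows.

For $g=2k-2$ we use the divisor of curves with a $\mathfrak g^1_k$ violating the Petri condition. By \cite[Theorem~2]{EH} its class is proportional to $(6k^2+k-6)\lambda_1-\sum f_i\delta_i$, with $f_0=k(k-1)$ and $f_i\geq f_1=(2k-3)(3k-2)$ for $i\geq1$. This gives the claim once we show that it contains neither non-hyperelliptic minimal component. We refine the dimension count of \cite[Lemma~6.8]{CCM}.

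Let $\Sigma\subset\Mb_g$ be the stratum of two elliptic curves $X_1,X_2$ meeting at $g-1$ points $q_j$. It has dimension $2g-2$. Put a holomorphic differential on $X_1$ and one with divisor $Mz-2\sum q_j$ on $X_2$. The global residue condition follows from the residue theorem, so this smooths into the minimal stratum (\cite{BCGGM1}). The parity is that of $1+h^0(X_2,(g-1)z-\sum q_j)$, and both parities occur for suitable $z$. A general $X\in\Sigma$ is not hyperelliptic. It therefore suffices to show that $X$ is not in the Petri divisor.

Consider the normalized stack of admissible covers of degree $k$, with $3g$ simple branch points. Take a point over $X$. Its boundary stratum $\Sigma'$ dominates $\Sigma$. Since $g-1>k$, both $X_1$ and $X_2$ map to the same component $C$ of the target. The $r$ special points of $C$ determine $X$ up to finitely many choices, so $r\geq2g+1$.

For a special point $x$ let $b_x\geq1$ count the branch points at or beyond $x$. Put $k_x=\sum_Y(g_Y-1+\nu_Y)$, where $Y$ runs over the connected components of the cover beyond $x$ and $\nu_Y$ counts the nodes of $Y$ over $x$. Riemann--Hurwitz gives $b_x\geq2k_x$, hence $b_x\geq k_x+1$. At least two components lie over $C$, with total genus two, so $\sum k_x\geq g-1$. Thus
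\[ 3g=\sum_xb_x\geq g-1+r\geq3g. \]
Equality forces $b_x\le2$ for all $x$. Hence $\dim\Sigma'=r-3=\dim\Sigma$, and the fiber over $X$ is finite.

At each point of this fiber $\Sigma'\to\Sigma$ is \'etale. The $g-1$ node parameters of $X$ pull back, up to units, to monomials in $g-1$ boundary coordinates. By finiteness they are powers of distinct coordinates. So over smooth curves near $X$ the space of admissible covers has only interior points, and it is \'etale over $\mathcal M_g$. Every $\mathfrak g^1_k$ on such a curve yields an admissible cover, and hence satisfies the Petri condition.
\end{proof}

\section{Twisted Weierstrass divisors}\label{sec:W}

In this section we bound the vanishing of the generalized Weierstrass divisors along the boundary. The twisting is that of \cite[Section~7]{CCM}, but we allow twists of arbitrary size.

Let $q_p$ be the function that equals $x^2$ at the integers $x\equiv p\bmod2$ and is affine in between. Put
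\[ Q_v(\ep,u)=2\ep_vu+\sum_{e\ni v}\frac{1-q_{p_e}(up_e)}{p_e}. \]
Directly from the definition,
\begin{equation}\label{eq:Q}
\begin{gathered}
Q_v(\ep,0)=\sum_{e\ni v,\ p_e\text{ even}}\frac1{p_e},\qquad Q_v(\ep,u)\geq2\ep_vu-P_vu^2,\\
Q_v(\ep,\pm1/p_v)=\pm2\ep_v/p_v\quad\text{for odd }v.
\end{gathered}
\end{equation}

We also need a reduced divisor $\cH$, made of two parts. The first is the closure of the locus of hyperelliptic curves in $B$ whose zeros form exactly two orbits under the involution. This requires $n\le4$. The second is the boundary divisor where a tail carrying all markings is attached to a differential in the hyperelliptic minimal component.

\begin{prop}\label{prop:W}
Consider one of the following data.
\begin{itemize}
\item[(i)] An admissible $\ep$ with $h^0(\sum\alpha_iz_i)=1$ generically, and with all $|\ep_i|\le3$ if $n\le4$. Put $C=\sum\ep_i^2\psi_i-2\sum_{i<j}\ep_i\ep_j\Delta_{ij}$.
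\item[(ii)] For $B$ of even spin, two indices $i,j$, possibly equal. Put $\ep=2\mathbf e_i-2\mathbf e_j$ and $C=4(\psi_i+\psi_j)$.
\end{itemize}
For each $\Gamma$ let $Q(\Gamma)$ be either $\sum_vQ_v(\ep,u_v)$ with arbitrary rational $u_v$, or $\sum_vQ_v(\ep,u)+8(v^\top-1)$ with a rational $u\in[0,1]$. Then the class
\begin{equation}\label{eq:W}
W=24\xi+\kappa-2\delta+3C+3[P^--Q]-24\cH
\end{equation}
is effective. In case (ii), if $v$ is odd, rational and carries both $i$ and $j$, its summand in the first choice of $Q(\Gamma)$ may be replaced by $8/p_v$.
\end{prop}

\begin{proof}
Let $L=\cO(\sum\alpha_kS_k)$ in case (i) and $L=\cO(\sum\frac{m_k}2S_k)$ in case (ii). Write $L'=\omega_\pi\otimes L^{-1}$. The differential factors as $\omega=s_1s_2$, where $s_1$ is the canonical section of $L$. By Grothendieck--Riemann--Roch, $\Theta(L)=-c_1(R\pi_*L)$ satisfies
\begin{equation}\label{eq:Theta}
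24\,\Theta(L)=\kappa-2\delta-3\pi_*\bigl((2L-\omega_\pi)^2\bigr).
\end{equation}

\emph{The section.} Locally $R\pi_*L$ is represented by a square matrix $\sA_0$, and $R\pi_*L'$ by its transpose. In case (i) put $\sA=\sA_0$. In case (ii) put
\[ \sA=\begin{pmatrix}\sA_0&\mathsf c\\ \mathsf r&0\end{pmatrix}, \]
where $\mathsf r$ represents evaluation of $L$ at $S_j$ and $\mathsf c$ evaluation of $L'$ at $S_i$. By assumption, or by Lemma~\ref{le:h0}, the generic kernels of $\sA$ and of its transpose are spanned by $s_1$ and $s_2$. Hence the adjugate of $\sA$ is $F\,s_1\otimes s_2$. Here $F$ is a non-zero rational section of $\Theta(L)+\xi$ in case (i), and of $\Theta(L)+\xi+S_j^*L+S_i^*L'$ in case (ii).

Over a general disc transverse to any divisor, the adjugate is an element of $H^0(L)\otimes H^0(L')$. So $F\omega$ is a regular section of $\omega_\pi$. Since $\omega$ does not vanish on the whole central fiber, $F$ is regular. The same argument applies after base change, to any extension of $L$ to a semistable model.

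The general fiber of $\cX$ over $\cH$ is smooth and hyperelliptic. In case (i) it has $h^0(L)\geq2$. This is clear on the boundary part of $\cH$. On the other part the zeros of maximal order have $m_k\geq7$, so $\alpha_k\geq2$. In case (ii) it has $h^0(L)\geq3$. Thus $\sA$ has corank at least two, and $F$ vanishes along $\cH$.

\emph{Twisting.} Take a general disc transverse to $D_\Gamma$. After a base change, with parameter $t$, the differential vanishes to a sufficiently divisible order $\ell$ on the bottom components. On the regular model each essential edge becomes a path with $\ell/p_e$ steps, and the vanishing order $f$ of $\omega$ grows by $p_e$ at each step.

Choose a function $U$ on the components that is $0$ on the top level and $\ell u_v$ on $v$. Take its increments along $e$ among the two integers congruent to $p_e$ modulo $2$ that enclose $u_vp_e$. Their squares add up to $\ell q_{p_e}(u_vp_e)/p_e$. Twist $L$ by the vertical divisor with multiplicities $(f+U)/2$. Modulo pullbacks, $2L-\omega_\pi$ is then $\sum\ep_kS_k+U$ in case (i) and $U$ in case (ii). In case (ii), $S_j^*L+S_i^*L'$ is $\frac12(\psi_i+\psi_j)$ plus the local term $\frac12U\cdot(S_j-S_i)$. In both cases \eqref{eq:Theta} and the regularity of $F$ give the coefficient
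\[ 3\sum_v\Bigl(\sum_{e\ni v}\frac{q_{p_e}(u_vp_e)}{p_e}-2\ep_vu_v\Bigr) \]
of $\ell_\Gamma D_\Gamma$. This is \eqref{eq:W} for the first choice of $Q(\Gamma)$.

\emph{Several top vertices.} Suppose all $u_v$ equal $u\in[0,1]$. Then $s_1$ and $s_2$ are regular and non-zero on all top components. On all bottom components they vanish to orders $\ell_1=\ell(1+u)/2$ and $\ell_2=\ell(1-u)/2$.

Cover the central fiber by the open set $U_0$ of smooth points on bottom components and by disjoint neighborhoods $U_a$ of the top components together with their paths, for $1\le a\le v^\top$. Let $s_{1,a}$ equal $s_1$ on $U_a$ and zero on the other sets. It is a section of $L$ modulo $t^{\ell_1}$. For $\ell_1>0$ these sections are independent modulo $t$. Define $s_{2,a}$ likewise. The obstruction to lifting $s_{1,a}$ is a cocycle on the sets $U_0\cap U_b$, where every $s_{2,b}$ vanishes modulo $t^{\ell_2}$. So its Serre pairing with $s_{2,b}$ is zero modulo $t^{\ell_2}$. In case (ii) these sections also vanish along all $S_k$.

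Choose bases that start with lifts of these sections. Then the first $v^\top$ columns of $\sA$ are divisible by $t^{\ell_1}$, the first $v^\top$ rows by $t^{\ell_2}$, and their common entries by $t^{\ell}$. The adjugate, and hence $F$, is therefore divisible by $t^{\ell(v^\top-1)}$. This justifies the second choice.

\emph{The last claim.} Take $u_v=1/p_v$ and $k=\ell/p_v$. Then $Q_v(\ep,u_v)=0$ and the increments of $U$ on the edges at $v$ are $\pm1$. Arrange that the last $k$ increments on each of these edges are $+1$. Now $L$ has degree $-1$ on $v$ and degree $0$ on the nearest $k-1$ components of each path. For any section of $L$, the vanishing order must drop from $v$ to some neighbor, and it then keeps dropping along that path for $k$ steps in all. So every section vanishes to order at least $k$ on $v$. Thus $\mathsf r$ is divisible by $t^k$ on $\ker\sA_0$. Putting $\sA_0$ in Smith normal form shows that the adjugate of $\sA$ is divisible by $t^k$, and so is $F$.
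\end{proof}

\section{Ages of degenerations and extension of forms}\label{sec:ext}

The goal of this section is to prove the following two criteria.

\begin{prop}\label{prop:critlab}
Let $A,b,w\geq0$ satisfy
\begin{equation}\label{eq:C}
A+b\geq1,\qquad \tfrac23A+\tfrac32w+2b\geq1,\qquad \tfrac12A+\tfrac{17}6w+2b\geq1.
\end{equation}
Let $R(\Gamma)\geq4$ if $v^\top\geq2$, and $R(\Gamma)\geq\sum_vR_v$ if $v^\top=1$. Assume that $R_v\geq4/p_v$ if $E_v=1$. For $E_v\geq2$ put $R_v'=R_v-bP_v^-$ and assume:
\begin{itemize}
\item[(R1)] $R_v'\geq A/p_v+\min(w/3,A/p_v)$;
\item[(R2)] $R_v'\geq2w\min(g_v,2)$;
\item[(R3)] $R_v'\geq A/p_v+2w$ if $g_v\geq1$ and $p_v\le4$;
\item[(R4)] $R_v\geq2/p_v$ if $v$ has exactly two edges, with the same even prong.
\end{itemize}
Put $\cD=D_h+T+\cH+[R]$. If $K+D-\cD$ is big, then $B$ is of general type.
\end{prop}

\begin{prop}\label{prop:critunlab}
Let $R=\frac78P^-+4P^\sep$, except that $R=2/p$ if $n\le2$ and $\Gamma$ consists of two vertices joined by two edges with the same even prong $p$. Put
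\[ \cD=D_h+T+\cH+[R]+\sum_{i<j,\ m_i=m_j}\Delta_{ij}. \]
If $K+D-\cD$ is big, then $B/\Aut(\mu)$ is of general type.
\end{prop}

Let $\fS$ be trivial in the first case and $\Aut(\mu)$ in the second. The stack $[B/\fS]$ has trivial generic stabilizer by \cite[Lemma~2.4]{CCM}.

\subsection{Arcs and their age}

An \emph{arc} is a family in $[B/\fS]$ over a punctured disc with parameter $t$, together with a differential $\omega$, both meromorphic at $t=0$. After base change it has a limit in $\Bb$. The monodromy induces an automorphism $\tau$ of the limit curve, which permutes the markings through $\fS$. In this subsection and the next, a vertex is any vertex of the dual graph of this curve.

Each node has an equation $xy=t^{l_e}$, and we call the rational number $l_e>0$ its \emph{length}. Each vertex has a rational \emph{depth} $f$, the order of $\omega$ on it. The depths at the ends of $e$ differ by $p_el_e$. Cutting the graph at a general depth $f$ between the extreme ones gives a two-level graph $\Gamma_f$. Let $\Phi$ be the order of $\cD$ along the arc. The orders of $D_h$ and $[R]$ are
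\[ \sum_{e\text{ horizontal}}l_e\qquad\text{and}\qquad\int R(\Gamma_f)\,df. \]
In both propositions a tail edge gives $\Phi\geq l_e$, and an essential separating edge gives $\Phi\geq4l_e$.

The homology of a nearby smooth fiber relative to its zeros is filtered by the cycles supported in depth at least $f$. Let $H_f$ be the graded pieces. We define
\[ \age=\sum_f\ \sum_{\theta}\{\theta-f\}, \]
where $e^{2\pi i\theta}$ runs over the eigenvalues of the monodromy on $H_f$ and $\{\cdot\}$ is the fractional part. The eigenvalues are closed under conjugation, so the direction of the monodromy does not matter.

\begin{lemma}\label{le:order}
Suppose that $\Phi+\age\geq1$ for every arc, except possibly for those with limit in $B$ and trivial $\tau$. If $K+D-\cD$ is big, then $B/\fS$ is of general type.
\end{lemma}

\begin{proof}
For suitable $m$, the $\fS$-invariant sections of $m(K+D)$ that vanish on $m\cD$ define a generically finite map. We show that they are regular along every prime divisor $Y$ of a smooth projective model. Take a local equation $t$ at a general point of $Y$ and consider the transverse arcs. If they have limit in $B$ and trivial $\tau$, the map to $[B/\fS]$ extends and there is nothing to prove.

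Otherwise choose a basis of generalized eigenvectors of the monodromy adapted to the filtration, with depths $f_j$ and eigenvalues $e^{2\pi i\theta_j}$. The $j$-th period is a series in $t$ with exponents in $\theta_j+\bZ$, whose coefficients are polynomial in $\log t$ and holomorphic along $Y$. Up to logarithms it is $O(|t|^{f_j})$. So all its exponents are at least $f_j+\{\theta_j-f_j\}$. Hence $\Omega$, as a logarithmic form, vanishes along $Y$ to order at least $\sum f_j+\age$.

On the other hand, the divisor of $\Omega$ on $\Bb$ is $[N^\perp]$. So $\Omega$ is $t^{\sum f_j}$ times a local generator of $K+D$, and this generator has logarithmic order at least $\age$. Our pluricanonical forms therefore have order at least $m(\Phi+\age-1)\geq0$ along $Y$.
\end{proof}

\subsection{Arcs of small age}

The following analysis parallels that of \cite[Section~4]{CCM}. For a $\tau$-orbit $O$ of vertices, let $X_O$ be the union of its components with nodes and markings removed. Let $G_O$ be the group generated by $\tau$ on $X_O$, and let $\rho_O$ be minus the Euler characteristic of $X_O/G_O$. Let $c_f$ and $c_f^-$ be the numbers of connected components of the subgraphs of depth $\le f$ and $<f$.

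\begin{lemma}\label{le:structure}
If the hypothesis on arcs in Lemma~\ref{le:order} fails, then there is an arc with limit in $D$, with $\Phi+\age<1$ and $\age\in\{0,\frac13\}$, and with the following properties.
\begin{itemize}
\item[(a)] There are no horizontal edges and no essential separating edges.
\item[(b)] Every vertex is \emph{integral}, meaning $f\in\bZ$ and $G_O=1$, or \emph{half-integral}, meaning $f\in\frac12+\bZ$ and $|G_O|=2$. If $\age=\frac13$, there is one exception $v_0$. It has $f\in\frac13+\bZ$ and $|G_O|=3$, it has an upward edge, and $\tau$ fixes all its edges.
\item[(c)] At each depth $f\notin\bZ$ we have $\sum_O\rho_O=c_f^--c_f$.
\end{itemize}
\end{lemma}

\begin{proof}
Take an arc for which the hypothesis fails. We use two numerical facts. A coset of the $k$-th roots of unity among the eigenvalues on $H_f$ contributes at least $(k-1)/2$ to the age. The primitive $k$-th roots of unity together contribute at least $1$ unless $k\in\{1,2,3,4,6\}$ (\cite[Lemma~4.8]{CCM}).

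\emph{Step 1.} For every $f$, the automorphism $\tau$ fixes each component of the subgraph of depth $\le f$. Otherwise take the least $f$ where some component has an orbit of size $k\geq2$. This component lies entirely at depth $f$, so it has positive genus. Its orbit contributes at least two cosets of the $k$-th roots of unity to $H_f$, which is too much.

\emph{Step 2.} Let $G=G_O$, and let $G_1,\dots,G_r$ be the stabilizers over the branch points of $X_O\to X_O/G$. As a virtual representation, $H_1(X_O)-H_0(X_O)$ equals
\[ U_O=\rho_O\,\bC[G]+\sum_{j=1}^r\bigl(\bC[G]-\bC[G/G_j]\bigr). \]
The faithful characters have multiplicity $\rho_O+r$, which is positive by stability. Every vertex has a special point that is not a pole. So $\rho_O\geq0$ unless $X_O/G\cong\bC$, in which case there are no poles and $O$ is a single vertex by Step~1. In particular, only the trivial character can have negative multiplicity.

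By Lefschetz duality, $H_f$ is dual to the first homology of the punctured subsurface of depth $\le f$ modulo that of depth $<f$. The latter injects, since every component of the complement contains a zero. Additivity of Euler characteristics gives
\begin{equation}\label{eq:Hf}
H_f=\sum_OU_O+(c_f-c_f^-)\cdot\mathbf 1,
\end{equation}
up to one correction. An orbit of $k$ horizontal edges whose branches are interchanged by $\tau^k$ adds the roots of $x^k=-1$ and removes those of $x^k=1$.

\emph{Step 3.} Suppose that the stabilizer of the branches of a horizontal node acts trivially on the adjacent components. Then the lengths in its orbit add up to a positive integer, and $\Phi\geq1$. So a correction as above requires an orbit with $|G_O|\geq4k$. Let $o\geq4$ be the largest $|G_O|$ at this depth. The primitive $o$-th roots of unity are not removed by any correction. Hence $o\in\{4,6\}$ and $k=1$. Then $\tau$ changes the sign of a residue, so $f\in\frac12+\bZ$, and these roots contribute $1$. We conclude that \eqref{eq:Hf} holds without correction and that $|G_O|\in\{1,2,3,4,6\}$.

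\emph{Step 4.} Since $\tau$ acts on the limit differential at depth $f$ by $e^{\pm2\pi if}$, we have $|G_O|f\in\bZ$. If $f\in\frac12\bZ$, a pair of non-real eigenvalues would contribute $1$. So then all $|G_O|\le2$, and the terms of the age at this depth are $0$ or $\frac12$.

If $|G_O|=4$, then $f\equiv\pm\frac14$ modulo $\bZ$. The terms at this depth lie in $\frac14\bZ$, and the eigenvalues $\pm i$ give a term $\frac12$. If $|G_O|=3$, then $f\equiv\pm\frac13$, and the faithful characters contribute at least $\frac13$.

Suppose $|G_O|=6$. If $\rho_O\geq0$, then $U_O$ contains $\bC[G]-\bC[G/G']$ with $|G'|=2$ or $3$. This is a coset of cube roots of unity or two cosets of square roots, which is too much. So $\rho_O=-1$ and the $G_j$ generate $G$. Each $G_j$ acts faithfully on the differential, so $f\equiv\mp\frac16$. A pair of faithful characters contributes $\frac13$ or $\frac23$ respectively. Any other non-trivial character, with its conjugate, would raise the age to at least $1$. All orbits at this depth are of the same kind, so the trivial character is absent by \eqref{eq:Hf}.

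Thus the terms lie in $\frac13\bZ$ at the depths with $|G_O|\in\{3,6\}$. Altogether, the age is one of
\begin{equation}\label{eq:list}
0,\quad\tfrac13,\quad\tfrac12,\quad\tfrac23,\quad\tfrac13+\tfrac13,\quad\tfrac12+\tfrac14,\quad\tfrac12+\tfrac13.
\end{equation}

\emph{Step 5.} Suppose the limit lies in $B$ and $\tau\neq1$. Then $|G|(\rho_O+r)\geq M+n>28$, so the faithful characters have multiplicity at least five. This forces $|G|=2$ and $f\equiv\frac12$, and then $\age=(\rho_O+1)/2$. If $\rho_O=-1$, the limit lies in a hyperelliptic component, which is excluded. If $\rho_O=0$, it lies on $\cH$, so $\Phi+\age\geq\frac12+\frac12$. Hence the limit lies in $D$.

\emph{Step 6.} In the last five cases of \eqref{eq:list} the age is $1-1/o$, where $o$ is the common denominator of its terms. Base change of degree $o$ gives an arc of age $0$ on which $\cD$ has order $o\Phi<1$. So we may assume $\age\in\{0,\frac13\}$.

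Now no term equals $\frac12$, so orbits with $|G_O|=2$ are half-integral. If the age is $\frac13$, exactly one orbit has $|G_O|\in\{3,6\}$, and $H_f$ has dimension two at its depth. The trivial character is absent at non-integral depths, which is (c). Every $G_O$ acts faithfully on the differential, so no non-trivial element fixes a simple pole. By the start of Step~3 there are no horizontal edges.

All lengths lie in $\frac12\bZ$ for age $0$ and in $\frac16\bZ$ for age $\frac13$. So there is no essential separating edge, which completes (a). If the exceptional orbit had $\rho_O=-1$, then $X_O$ would be a once-punctured torus, contradicting (a). So it has $|G_O|=3$, and it has an upward edge by (c). Its edges are fixed by $\tau^2$ and $\tau^3$, hence by $\tau$. This proves (b).
\end{proof}

For such an arc, an edge between integral vertices has length at least $1$, and an edge not adjacent to $v_0$ has length at least $\frac12$. An edge at $v_0$ has length at least $\frac16$, and at least $\frac13$ if its other end is integral.

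\subsection{Proofs of the criteria}

\begin{proof}[Proof of Proposition~\ref{prop:critlab}]
Take an arc as in Lemma~\ref{le:structure}. Put $l_0=\frac12$ if its age is $0$ and $l_0=\frac13$ otherwise. We derive the contradiction $\Phi\geq2l_0$.

If some $\Gamma_f$ has $v^\top\geq2$, this holds on an interval of length at least $\frac12$, respectively $\frac16$, and we are done. So assume $c_f=1$ throughout. By (c), a non-integral top vertex has $\rho_O=-1$ and every other non-integral orbit has $\rho_O=0$. Such an orbit has exactly one orbit of special points that are not poles, and at most one orbit of poles. Hence the non-integral orbits form descending \emph{chains}. A chain starts at the top vertex or with a single edge from an integral vertex. It ends with a marking or with a single edge to an integral vertex.

Suppose a chain starts at the top vertex. If this vertex has one edge, that edge is a tail edge by (a). The limit then lies on $\cH$, and $T$ and $\cH$ each contribute at least $\frac12$. Otherwise the top vertex has two interchanged edges of prong $p$ and length $l\in\frac12\bZ$, with $pl\in\bZ$. For even $p$, (R4) gives $\Phi\geq2l\geq1$. For odd $p$ we have $l\geq1$, and (R1) gives $\Phi\geq(A+b)l\geq1$.

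A chain that starts with an edge and ends with a marking contradicts (a). So we may assume that all chains join two integral vertices. Let $e$ be an edge with the largest prong $p$. It contributes at least $l_e$ to $\Phi$, through $T$ or by (R1). We may thus assume that $e$ belongs to a chain. The sum of the prongs increases strictly along a chain, so $e$ is its last edge. If the first edge $e_1$ has prong $p_1$, then $p=p_1+2h$, where $h\geq1$ is the genus of the chain.

The first and last edges of any chain have length at least $l_0$. By (a), the ends of our chain are joined by another path. That path contains an edge between integral vertices or runs through another chain. So the essential edges have total length at least $4l_0$, and
\[ \Phi\geq4bl_0+\int\sum_vR_v'\,df. \]
We integrate over the disjoint intervals of depths crossed by $e$ and by $e_1$. They have lengths at least $pl_0$ and $p_1l_0$. On the second one, the bottom vertex adjacent to $e_1$ has genus at least $h$. There are three cases.
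\begin{itemize}
\item If $A/p\le w/3$, then (R1) gives $\Phi/l_0\geq4b+2A$.
\item Otherwise, if $p\le4$, then $p\geq3$ and $p_1\geq p/3$. Now (R1) and (R3) give $\Phi/l_0\geq4b+(A+w)+(A/3+2w)$.
\item Otherwise $p\geq5$ and $p_1\min(h,2)\geq2$. Now (R1) and (R2) give $\Phi/l_0\geq4b+(A+5w/3)+4w$.
\end{itemize}
Each bound is at least $2$ by \eqref{eq:C}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:critunlab}]
Again take an arc as in Lemma~\ref{le:structure}. Suppose first that its age is $\frac13$. By (c), the upward edges of $v_0$ lead to distinct components above it, and $v_0$ has at most one downward edge. If $v_0$ has an essential edge, it therefore lies on a cycle with at least three edges. Then $\Phi\geq\frac78(\frac16+\frac16+\frac12)>\frac23$. Otherwise $v_0$ is rational and its upward edge is a tail edge. By stability it carries three permuted zeros, so $T$ and the $\Delta_{ij}$ give $\Phi\geq\frac56$.

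Suppose the age is $0$. Each essential edge contributes at least $\frac7{16}$ and each tail edge at least $\frac12$. By (a), the graph has two vertices, joined by one tail edge or by two essential edges, all of length $\frac12$. Some vertex is then half-integral. By (c) it has $\rho_O=-1$ if it is on top and $\rho_O=0$ if it is at the bottom.

In the case of a tail edge, either the limit lies on $\cH$ or the tail carries two permuted zeros. Both give $\Phi\geq1$. In the other case the value of $\rho_O$ shows that $\tau$ interchanges the two edges. So both vertices are half-integral and the common prong is even. The zeros form a single orbit, so $n\le2$. Hence $R=2/p$ and $\Phi\geq1$.
\end{proof}

\section{General type for labeled zeros}\label{sec:lab}

In this section we prove Theorem~\ref{thm:lab}. By \cite[Theorem~1.4]{CCM} we may assume that $B$ is not the odd spin minimal component.

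\subsection{The numerical conditions}

Choose the data of Proposition~\ref{prop:W} at random, and write the expectation of $C$ as
\[ \bE\,C=\sum_i\sigma_i\psi_i+2\sum_{i<j}\gamma_{ij}\Delta_{ij}. \]
In case (i) this means $\sigma_i=\bE\,\ep_i^2$ and $\gamma_{ij}=-\bE\,\ep_i\ep_j$. Our distributions will satisfy
\begin{equation}\label{eq:cut}
\bE|\ep_S|\geq\tfrac12\qquad\text{for all }\emptyset\neq S\subsetneq\{1,\dots,n\}.
\end{equation}
For $v^\top\geq2$ we take the second choice of $Q(\Gamma)$ with $u=0$. For $v^\top=1$ we take the first choice, with $u_v=\pm1/p_v$ of the sign of $\ep_v$ if $v$ is odd, and $u_v=0$ otherwise. We use the last claim of Proposition~\ref{prop:W} whenever it applies. Let $\bar Q_v\geq0$ be the expected summand of $v$. For $v^\top=1$, \eqref{eq:Q} and \eqref{eq:cut} give
\begin{equation}\label{eq:Qbar}
\bar Q_v\geq1/p_v,\quad\text{unless $v$ is odd and carries all markings.}
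\end{equation}

Given $A\geq\frac79$, $w>0$ and $d_1,\dots,d_n\geq0$, put $d=\sum d_i$, $y=1-A/3-w$ and $b=\beta y-A/3$. We require $y>0$ and
\begin{align}
&8A-1=wM+d,\qquad a_id_i\le1+wm_i-A\sigma_i,\tag{N1}\\
&d_im_j+d_jm_i\geq2A\gamma_{ij},\tag{N2}\\
&A+b>1.\tag{N3}
\end{align}
By \eqref{eq:rel}, \eqref{eq:K}, \eqref{eq:W} and the equation in (N1),
\begin{multline}\label{eq:master}
K+D-\tfrac A3\,\bE W-y\,\BN=(A+b)D_h+T+8A\,\cH+[R]\\
+\sum_{i<j}(d_im_j+d_jm_i-2A\gamma_{ij})\Delta_{ij}+\sum_i(1+wm_i-A\sigma_i-a_id_i)\psi_i,
\end{multline}
where
\[ R=\sum_v\bigl(w\chi_v+d_v+bP_v^-+A\bar Q_v\bigr)+7.4\,yP^\sep+(8A-1)(v^\top-1). \]
For $v^\top=1$ let $R_v$ be the summand of $v$, increased by $7.4\,y/p_v$ if $E_v=1$. Condition (R4) follows from \eqref{eq:Q} and (N3). We check the other hypotheses of Proposition~\ref{prop:critlab} below.

The conditions on $y$ and $b$ will hold strictly. We can therefore lower the coefficient $y$ of $\BN$ slightly, which adds a positive multiple of $\kappa$ to the right side of \eqref{eq:master}. Then $K+D-\cD$ is big if $\kappa$ is big, or if all inequalities in (N1) are strict.

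\begin{lemma}\label{le:num}
Suppose (N1) holds with $A=1-\eta$ and $0\le\eta\le\frac29$, and that
\begin{equation}\label{eq:range}
wM+8\eta\geq\tfrac{14}3,\qquad w+\eta\le\tfrac29\quad\text{or}\quad w+\eta<\frac7{M+7/5}.
\end{equation}
Then $y>0$, and (N3) and \eqref{eq:C} hold strictly. Moreover $R$ satisfies the hypotheses of Proposition~\ref{prop:critlab}, except possibly (R1) for $g_v=0$. This last condition also holds if all $d_i\geq w/3$ and $d\geq w$.
\end{lemma}

\begin{proof}
We have $A+b-1\geq(2\beta-1)/3-\beta(w+\eta)$. The number $(2\beta-1)/(3\beta)$ exceeds $\frac29$. It equals $\frac5{21}$ for $g=15$ and $\frac{29}{125}$ for $g=16$. It is thus at least $7/(M+\frac75)$, and (N3) follows. In particular $b>0$. Also $w<\frac5{21}$, so $y>\frac37$. Finally $wM\geq\frac{14}3-8\eta>3A$.

The second expression in \eqref{eq:C} is $\frac32w+2\beta y>\frac32(w+y)\geq1$. For the third put $z=1-\beta<\frac14$. Then $w+\eta/2\geq14/(3M)>z/2$, and
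\[ \tfrac12A+\tfrac{17}6w+2b\geq\tfrac76-\tfrac43z+(\tfrac56+2z)(w+\tfrac\eta2)>1+(\tfrac14-z)(\tfrac23-z)>1. \]

For $v^\top\geq2$ we have $R\geq8A-1\geq4$. Let $v^\top=1$ and $p=p_v$. If $\bar Q_v\geq1/p$, then $R_v\geq(1+7.4y)/p\geq4/p$ for $E_v=1$, and $R_v'\geq A/p+2wg_v+d_v$ for $E_v\geq2$. This gives all claims for $v$.

By \eqref{eq:Qbar} it remains to treat odd $v$ with $\chi_v+P_v=M$.
\begin{itemize}
\item If $E_v=1$, then $\chi_vp\geq M-1$, so $pR_v\geq7.4y+w(M-1)\geq4$.
\item If $E_v\geq2$ and $g_v\geq1$, then $2\le E_v\le\chi_v$ and $M\le(p+1)\chi_v$. So $R_v'\geq w\chi_v\geq3A/(2p)$, which gives (R2). Condition (R1) follows from $\chi_v-\frac13\geq\frac56\chi_v$. For $p\le3$ we have $\chi_v\geq7$ and $\chi_v-2\geq\frac57\chi_v$, which gives (R3).
\item If $g_v=0$, then $M\le2p(\chi_v+1)$. So $d\geq w$ implies $R_v'-w/3\geq\frac23w(\chi_v+1)\geq A/p$.\qedhere
\end{itemize}
\end{proof}

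\subsection{The choice of weights}

For $n<M$ put $\theta_i=(m_i-1)/(M-n)$. These numbers are not needed in case (a) below.

\begin{lemma}\label{le:random}
Let $n\geq2$. There is a random admissible $\ep$ with $|\ep_i|\le3$ that satisfies \eqref{eq:cut} and
\[ \sigma_i=1+(s-1)\theta_i,\qquad\gamma_{ij}=\gamma+\lambda(\theta_i+\theta_j), \]
for each of the following choices.
\begin{itemize}
\item[(a)] $(s,\gamma,\lambda)=(1,\frac1{n-1},0)$. If $n\geq8$ and all $m_i$ are even, we can arrange that some $\ep_i$ always equals $2$.
\item[(b)] $(s,\gamma,\lambda)=(n-1,0,1)$ for $n\le4$, and $(s,\gamma,\lambda)=\bigl(3,\frac{n-4}{(n-1)(n-2)},\frac2{n-2}\bigr)$ for $5\le n\le10$.
\end{itemize}
\end{lemma}

\begin{proof}
An odd \emph{standard} variable takes the values $\pm1$ with probability $\frac12$ each. An even one takes the values $\pm2$ with probability $\frac18$ each and is zero otherwise. Both have variance one.

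We use two joint laws of three standard variables with sum zero. If all are even, each permutation of $(2,-2,0)$ has probability $\frac1{16}$ and the remaining mass is at the origin. If the first two are odd, $\pm(1,-1,0)$ have probability $\frac38$ each and $\pm(1,1,-2)$ have probability $\frac18$ each.

These laws let us \emph{split} a standard coordinate $X$ of a random vector as $X'+X''$, with any compatible parities, conditionally independently of the other coordinates. In every case
\[ \bE(X'\mid X)=X/2,\qquad\bE(X'X'')=-\tfrac12,\qquad\bE\Bigl(\min_c\bE\bigl(|X'-c|\bigm|X\bigr)\Bigr)\geq\tfrac12. \]
The last inequality shows that splitting preserves \eqref{eq:cut}. The first two identities show that its effect on covariances does not depend on parities.

For (a) start from $(X,-X)$ with $X$ standard. Fix a sequence of splittings ending with $n$ coordinates. Assign the markings to these coordinates uniformly at random, which determines all parities. The resulting covariances are symmetric, so $\sum\ep_i=0$ forces $\gamma_{ij}=1/(n-1)$. For the additional claim start instead from a uniformly random permutation of $(2,-2,0,\dots,0)\in\bZ^8$.

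For (b) choose an index $k$ with probability $\theta_k$, so that $m_k\geq2$. Start from $(X_1,\dots,X_s,\ep_k)$ with standard $X_a$ and $\ep_k=-\sum X_a$. Give the $X_a$ independent signs, and let the even ones be non-zero on disjoint events. If two are odd and one is even, let the even one be non-zero only when the odd ones differ. In all other cases take these events independent of the signs. The $X_a$ are uncorrelated and \eqref{eq:cut} holds. Also $|\ep_k|\le3$, so $|\ep_k|\le m_k$ by parity.

Split the $X_a$ into $n-1$ coordinates, assigned uniformly to the other markings. Conditionally on $k$ we get $\sigma_k=s$, $\gamma_{ik}=s/(n-1)=\gamma+\lambda$, and $\gamma_{ij}=\gamma$ for $i,j\ne k$. Averaging over $k$ gives the claim.
\end{proof}

\subsection{The general case}

Assume that $B$ is not an even spin component with $n\le7$. We use case (i) of Proposition~\ref{prop:W}. We take distribution (a) if $n\geq11$ or $B$ is of even spin, and (b) otherwise. This is allowed by Lemma~\ref{le:h0}.

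Put $A=1-\eta$ and take equality in (N1). Then
\begin{equation}\label{eq:di}
a_id_i=2d_0+w'(m_i-1),\qquad d_0=\frac{w+\eta}2,\qquad w'=w-\frac{A(s-1)}{M-n},
\end{equation}
with $w'=w$ if $s=1$. So $d_i$ is a convex combination of $d_0$ and $w'$. The equation $7-8\eta=wM+d$ makes $w$ an affine function of $\eta$.

Put $\gamma^*=\min(\frac19,\frac{10}{9n})$. For $0\le\eta\le2\gamma^*$ we have $w>0$, since otherwise $d\le\frac{10}9$ and the equation fails. Let $\eta\geq0$ be minimal with $d_0\geq\gamma^*$. Then either $\eta=0$ and $d\le wM/2$, or $w+\eta=2\gamma^*\le\frac29$ and $d\le\frac{20}9$. In both cases $wM+8\eta\geq\frac{14}3$ and $A\geq\frac79$.

In case (b) we claim that
\begin{equation}\label{eq:absorb}
w(M-n)>3A,\qquad\text{and}\qquad w(M-n)>4A\quad\text{if }n\le5.
\end{equation}
If $w\geq d_0$, then $d\le nw$ and $w(M+n)\geq8A-1\geq\frac{47}7A$. The claim follows from $M\geq28$. If $w<d_0$, then $\eta>0$ and $d_0=\frac19$. So $w(M-n)\geq8A-1-2n/9$, and the claim follows from $A\geq\frac79$.

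Hence in all cases $d_i>w/3$, and $d_i\geq w/2$ for $n\le5$. For $n=2$ we have $d\geq w\sum m_i/a_i\geq w(\frac12+\frac{14}{15})$. So always $d>\frac75w$. For $\eta=0$ this gives $w<7/(M+\frac75)$. Thus Lemma~\ref{le:num} applies, including its last sentence.

It remains to check (N2). Put $\nu=\min(d_0,w')>0$. From \eqref{eq:di} and $m_j/a_i+m_i/a_j\geq1$ we get
\[ d_im_j+d_jm_i\geq2d_0+\nu(m_i+m_j-2). \]
So (N2) holds strictly if $d_0>\gamma$ and $\nu(M-n)\geq2A\lambda$.
\begin{itemize}
\item For $n\geq11$ we have $\gamma^*>1/(n-1)$ and $\lambda=0$.
\item In case (b) we have $\gamma\le\frac1{10}<d_0$. Moreover $\lambda\le1$, and $\lambda\le\frac12$ for $n\geq6$. The second condition follows from \eqref{eq:absorb} and $d_0\geq\frac19$.
\item For even spin and $8\le n\le10$ we argue directly. Here $a_id_i\geq\frac29$ and $m_j/a_i+m_i/a_j\geq\frac43$. So the left side of (N2) is at least $\frac8{27}>\frac27\geq2\gamma$.
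\end{itemize}

Finally, lower all $d_i$ slightly and raise $w$ so as to keep the equation in (N1). The proof of Lemma~\ref{le:num} checks the conditions on $R$ using only (N3), $y>\frac37$, $wM>3A$, $d_i\geq w/3$ and $d\geq w$. These hold strictly, as do (N2) and \eqref{eq:C}, so they persist. The inequalities in (N1) become strict, and $B$ is of general type.

\subsection{Even spin with few zeros}

Let $B$ be of even spin with $n\le7$. The fibers of $B\to\mathcal M_g$ have tangent spaces of dimension $h^0(\sum z_i)-1$. So $\kappa$ is big by Lemma~\ref{le:h0}.

We use case (ii) of Proposition~\ref{prop:W}. For $n=1$ take $i=j=1$. For $n\geq2$, with probability $n/8$ take a uniformly random pair $i\ne j$. Otherwise take $i=j$, with probability proportional to $m_i$. Then \eqref{eq:cut} holds, and
\[ \sigma_i=1+(8-n)m_i/M,\qquad\gamma_{ij}=0. \]
In particular (N2) is automatic.

Let $v^\top=1$ and $g_v=0$. If $v$ is odd, its summand of $Q$ is $4/p_v$ for each of the two indices that it carries. Since $m_v\geq p_v$, we get
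\begin{equation}\label{eq:refund}
\bar Q_v=\sigma_v/p_v\geq1/p_v+(8-n)/M.
\end{equation}
If $v$ is not odd, it has at least two even prongs because $m_v$ is even. Then $\bar Q_v\geq2/p_v$.

\emph{Suppose $g\geq17$ or $n\geq5$.} Take $A=1$ and equality in (N1). Then $d_i=w'm_i/a_i$, where now $w'=w-(8-n)/M$, and $w'M+d=n-1$. Hence $w'\geq0$ and $\frac23nw'\le d\le nw$. This gives $wM\geq7M/(M+7)>\frac{14}3$. For $g\geq17$ we have $w\le\frac7{32}<\frac29$. For $g\le16$ we have
\[ d\geq\frac{2n(n-1)}{3M+2n}\geq\frac25,\qquad\text{so}\qquad w\le\frac{6.6}M<\frac7{M+7/5}. \]
Thus Lemma~\ref{le:num} applies. The remaining condition (R1) for $g_v=0$ follows from the two bounds on $\bar Q_v$ and from $d_v+(8-n)/M\geq\frac23w$.

\emph{Suppose $g\in\{15,16\}$ and $n\le4$.} Take $d_i=0$ and $w=(8A-1)/M$, with $A=1.06$ for $g=15$ and $A=1.01$ for $g=16$. The inequality in (N1) reads $A-1\le(nA-1)m_i/M$, and it holds. We find
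\[
\begin{array}{c|c|c|c}
g&w&y&b\\\hline
15&0.2671\ldots&0.3795\ldots&-0.0581\ldots\\
16&0.236&0.4273\ldots&-0.0089\ldots
\end{array}
\]
So (N3) holds, and
\[ w+b>\tfrac15,\qquad2w+\tfrac43b>\tfrac49,\qquad\tfrac{4A}M+b>\tfrac2{27},\qquad7.4y+w>3. \]
Since $b<0$, we apply Proposition~\ref{prop:critlab} with the triple $(1,0,\frac29)$ in place of $(A,b,w)$. This triple satisfies \eqref{eq:C}.

For $v^\top\geq2$ there are at most four bottom vertices, each contributing at least $2b$. So $R\geq4$. Let $v^\top=1$ and $p=p_v$. If $E_v=1$, then by \eqref{eq:Qbar} the number $pR_v$ is at least $1+7.4y+w$ or at least $b+7.4y+w(M-1)$. Both exceed $4$. If $E_v\geq2$, then
\begin{equation}\label{eq:neg}
R_v\geq2wg_v+b(1+1/p)+A\bar Q_v.
\end{equation}
We distinguish four cases.
\begin{itemize}
\item If $v$ is not odd, its two even prongs and $w+b>0$ give $R_v\geq2wg_v+2/p$.
\item If $v$ is odd and $g_v=0$, then \eqref{eq:refund} and \eqref{eq:neg} give $R_v\geq1/p+\frac2{27}$.
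\item If $g_v\geq1$ and $\bar Q_v\geq1/p$, then \eqref{eq:neg} gives $R_v\geq1/p+\frac49g_v$.
\item Otherwise $v$ is odd, carries all markings, and $g_v\geq1$. Then $R_v\geq\chi_v/5$. We have $\chi_v\geq\max(2,14/p)$, and $\chi_v\geq7$ for $p\le3$. This gives (R1), (R3), and (R2) for $p=1$. For $p\geq3$, (R2) follows from \eqref{eq:neg}.
\end{itemize}
So (R1)--(R3) hold in all cases. This completes the proof of Theorem~\ref{thm:lab}.\qed

\begin{rem}\label{rem:limit}
The conditions (N1)--(N3) cannot be met for all signatures in genus $13$ or $14$. For $\mu=(23,1)$ the only admissible vectors are $\pm(1,-1)$. Then (N1) and (N3) force $A>1.23$, while adding (N2) forces $A<1.12$. The conditions are also incompatible for $\mu=(25,1)$. Lowering the bound in Theorem~\ref{thm:lab} by this method would require other effective divisors.
\end{rem}

\section{General type for unlabeled zeros}\label{sec:unlab}

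In this section we prove Theorem~\ref{thm:unlab}. We first recall why the exceptions are uniruled. This is known in case (i). In case (ii) the multiple zeros impose at most $g-2$ conditions on the canonical system, so the simple zeros move in a pencil. In case (iii) the theta characteristic moves in a pencil. From now on we exclude these cases. By Theorem~\ref{thm:lab} we may also assume $n\geq2$.

\subsection{Classes from the Hodge index theorem}

For $c\in\mathbb R^n$ with coordinate sum $|c|$ put
\[ \hgt(c)=-\pi_*\Bigl(\Bigl(\sum_ic_iS_i-\frac{|c|}M\omega_\pi\Bigr)^2\Bigr). \]
By the Hodge index theorem this class is non-negative on every curve meeting $B$. So it is pseudo-effective by \cite{BDPP}. It is quadratic in $c$. For a random $c$, the class $\bE\,\hgt(c)$ is therefore monotone in the matrix of second moments of $c$, with respect to the order of quadratic forms.

Partition the markings into classes $J$ of zeros of equal order. Let $k_J=|J|$, so that $k_J\le M/2$. Identify $J$ with its indicator vector, and let $\Delta_J$ be the sum of the $\Delta_{ij}$ over pairs in $J$. Expanding $\hgt$ gives
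\begin{equation}\label{eq:hodge}
\psi_J-\Delta_J\succeq\tfrac12\hgt(J)+\Bigl(\frac12-\frac{k_J}M\Bigr)\psi_J,\qquad\Bigl(1+\frac2M\Bigr)\psi_i\succeq\hgt(\mathbf e_i).
\end{equation}

Take the second choice of $Q(\Gamma)$ in Proposition~\ref{prop:W}, with the same $u$ for all $\Gamma$. We will have $u=0$ if $n=2$ or if we use case (ii). In case (i), the formulas for $V$ and \eqref{eq:Q} give
\[ \hgt(\ep-u\mu)=C-\Bigl[\sum_v(2u\ep_v-u^2P_v)\Bigr]\succeq C-\Bigl[\sum_vQ_v(\ep,u)\Bigr]. \]
Subtract $\frac1{24}\bE W$ and $\frac{11}{12\beta}\BN$ from \eqref{eq:K}. The terms $\xi$ and $[v^\top-1]$ cancel. With $\cD$ as in Proposition~\ref{prop:critunlab} we obtain
\begin{equation}\label{eq:unlab}
K+D-\cD\succeq\Bigl(\frac{23}{24}-\frac{11}{12\beta}\Bigr)\kappa+\Psi,\qquad
\Psi=\sum_J(\psi_J-\Delta_J)-\tfrac18\bE\,\hgt(\ep-u\mu).
\end{equation}
The exceptional value $R=2/p$ is supplied by $Q_v(\ep,0)=2/p$. In case (ii) with $i=j$, the term $\frac18\bE\,\hgt(\ep-u\mu)$ is replaced by $\bE\,\psi_i$. The coefficient of $\kappa$ is positive for $g\geq103$.

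\subsection{Components that are not of even spin}

Let $J_1$ be the possibly empty class of simple zeros, and $k_1$ its size. Put $u=0$ if $k_1\le M/3$, and $u=k_1/(M-k_1)\le1$ otherwise. In the first case set $\bar\ep=0$. In the second set
\[ \bar\ep=u\mu-(1+u)J_1, \]
which equals $-1$ on the simple zeros. In both cases $|\bar\ep_i|\le m_i$ and $\sum\bar\ep_i=0$.

We round $\bar\alpha=(\mu+\bar\ep)/2$ at random, using the dependent rounding of \cite{Sri} for the class totals $\bar\alpha_J$. As long as two totals are non-integral, transfer mass between them, with mean zero, until one of them reaches an adjacent integer. Then distribute each total over its class as evenly as possible, uniformly at random and independently for the different classes.

This gives an admissible $\ep$ with mean $\bar\ep$. Each $\ep_i$ and each $\ep_J$ has variance at most one. The covariance form of the totals is a non-negative combination of forms $(x_J-x_{J'})^2$, so it is at most twice its diagonal. Given the totals, the covariance form on a class with $k_J\geq2$ is at most $k_J/(k_J-1)$ times the identity. Consequently
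\[ \bE\,\hgt(\ep-\bar\ep)\preceq{\sum_J}'\Bigl(\frac2{k_J^2}\hgt(J)+\frac{k_J}{k_J-1}\sum_{i\in J}\hgt(\mathbf e_i)\Bigr). \]
Here the sum runs over the classes on which $\bar\alpha_i$ is not an integer, and the second term is omitted if $k_J=1$. All these classes have $k_J\le M/3$. Indeed, for $u=0$ they consist of zeros of odd order. For $u>0$ they consist of multiple zeros, whose orders add up to less than $2M/3$.

We have $\bE\,\hgt(\ep-u\mu)=\hgt(\bar\ep-u\mu)+\bE\,\hgt(\ep-\bar\ep)$. The first term is zero for $u=0$. For $u>0$ it is $(1+u)^2\hgt(J_1)\preceq4\hgt(J_1)$, and then $J_1$ does not occur in the primed sum. Now apply \eqref{eq:hodge} to each class.
\begin{itemize}
\item A class with $k_J=1$ contributes at least $\bigl(1-\frac14(1+\frac2M)\bigr)\psi_J$ to $\Psi$.
\item A class with $k_J\geq2$ outside the primed sum contributes at least $(\frac12-\frac{k_J}M)\psi_J$.
\item A class with $k_J\geq2$ in the primed sum contributes at least
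\[ \Bigl(\frac12-\frac{k_J}M-\frac18\cdot\frac{k_J}{k_J-1}\Bigl(1+\frac2M\Bigr)\Bigr)\psi_J. \]
This coefficient is concave in $k_J$ and positive at $2$ and at $M/3$, hence positive.
\end{itemize}
So $\Psi\succeq\sum c_J\psi_J$ with all $c_J>0$, except that $c_J=0$ if $k_J=g-1$. There is at most one such class. For it, Lemma~\ref{le:h0} gives $h^0(\sum_{i\in J}z_i)=1$, so forgetting its points is generically finite on $B$. Hence the right side of \eqref{eq:unlab} is big, and Proposition~\ref{prop:critunlab} applies.

\subsection{Even spin components}

Use case (ii) of Proposition~\ref{prop:W} with $i=j$ and $u=0$. By \eqref{eq:hodge} we have $\sum_J(\psi_J-\Delta_J)\succeq\sum c_i\psi_i$, where $c_i=1$ on classes of size one and $c_i=\frac12-k_J/M$ on the others. Since $\mu\ne(2^{g-1})$, all $k_J\le M/2-2$. So each class contributes at least $1-4/M$ to $\sum c_i$. Thus $\sum c_i>1$ if there are at least two classes. The same holds for a single class with $k_J\geq3$, since then $k_J\le M/4$. In these cases choose $i$ with probability proportional to $c_i$. Then $\Psi$ dominates a positive combination of all $\psi_i$, and the right side of \eqref{eq:unlab} is big.

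There remains $\mu=(g-1,g-1)$ with $g$ odd. Choosing $i$ uniformly gives $\Psi\succeq-\frac2M(\psi_1+\psi_2)$. We bound this class in terms of $\kappa$.

In the proof of Proposition~\ref{prop:W}, the minors of $\sA_0$ of size two less than $\sA_0$ define a non-zero section of $\Theta(L)\otimes\bigwedge^2\pi_*L\otimes\bigwedge^2\pi_*L'$. Take the Wronskians of both pencils and multiply them. This gives a section of $\pi^*\Theta(L)\otimes\omega_\pi^4$ that vanishes to order $g-3$ along $S_1$ and $S_2$. With the twist $u=0$, \eqref{eq:Theta} and Proposition~\ref{prop:BN} give $24\,\Theta(L)\preceq\kappa+\delta\preceq3\kappa$. Intersecting the zero divisor with the nef class $\omega_\pi$ and pushing forward yields
\[ (g-3)(\psi_1+\psi_2)\preceq(M/8+4)\,\kappa. \]
For $g\geq103$ it follows that $\Psi\succeq-0.003\,\kappa$. The coefficient of $\kappa$ in \eqref{eq:unlab} is $\frac1{24}-\frac{11}{3(g-1)}>0.005$, and $\kappa$ is big because $n=2$. This completes the proof of Theorem~\ref{thm:unlab}.\qed

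\end{document}
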